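\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[lem]{}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{claim}{Claim}[lem]
\numberwithin{equation}{lem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
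\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\DM}{\operatorname{DM}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}

\title[Lefschetz operators and zero-cycles]
{Lefschetz operators, finite-dimensional motives and zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Lefschetz standard conjecture for Betti cohomology, we show that
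every Weil cohomology of complex varieties satisfies the hard Lefschetz theorem
with degrees taken modulo two, and deduce that a variety whose Lefschetz
operator extends to an $\mathfrak{sl}_2$-triple modulo algebraic equivalence has
a finite-dimensional Chow motive. Without any conjecture, we show that the
affine Lefschetz theorem for a Weil cohomology, extended to all varieties by
weight complexes, implies its hard Lefschetz theorem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ and $D\subset X$ an
effective divisor. A basic problem is to decide to what extent the zero-cycles
on $X$, or on $X\setminus D$, are controlled by cohomology. Over a finite field
the class field theory of Kerz--Saito \cite{KS} describes the Chow group with
modulus $\CH_0(X|D)$ by ramified local systems of rank one. Over any field, and
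for $D$ with simple normal crossing support, R\"ulling--Saito \cite{RS} map this
group onto the cohomology of a relative Milnor $K$-sheaf.

For a curve the theory rests on the Riemann--Roch theorem: the effective cycles
in a class of large degree in $\CH_0(X|D)$ form an affine space if $D\neq0$,
and a projective space if $D=0$. In terms of motives, this makes high symmetric
powers of $h^1(X)$ vanish. Kimura and O'Sullivan conjectured an extension to all
dimensions: the rational Chow motive $h(X)$ should be \emph{finite-dimensional},
that is, the sum of a motive killed by an exterior power and a motive killed by
a symmetric power, see \cite{Kimura}, \cite{AK}. If this holds, homologically
trivial self-correspondences of $X$ are nilpotent. For a complex surface one gets
Bloch's conjecture in the form that a self-correspondence which kills the
holomorphic two-forms is nilpotent on the Albanese kernel.

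From now on the base field is $\C$ and Chow groups have rational coefficients.
The following is known.
\begin{enumerate}[label=(\arabic*)]
\item Varieties dominated by products of curves have finite-dimensional
motives, see \cite{Kimura}.
\item For a surface with $p_g=0$, finite-dimensionality is equivalent to the
vanishing of the Albanese kernel, see \cite{GP}. A proof of this vanishing is
given in the recent manuscript \cite{OAI}; another was proposed in \cite{Gul}.
\item Assuming a form of the standard conjectures, Voisin \cite{Voisin} deduces
the generalized Bloch conjecture from the generalized Hodge conjecture for
general complete intersections.
\end{enumerate}
In view of (3) one asks what statements on homological equivalence imply about
rational equivalence for arbitrary varieties. We denote by (B) the Lefschetz
standard conjecture for the Betti cohomology of all smooth projective complex
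varieties. It follows from the Hodge conjecture. We write
$L\in\CH^{d+1}(X\times X)$ for the correspondence given by intersection with an
ample class. Our first result reduces finite-dimensionality to a property of
this single cycle.

\begin{thm}\label{intro:sl2}
Assume \textup{(B)}. Suppose there is $\Lambda\in\CH^{d-1}(X\times X)$ such
that $L$, $[L,\Lambda]$, $\Lambda$ form an $\mathfrak{sl}_2$-triple modulo
algebraic equivalence, or just modulo smash-nilpotent cycles. Then $h(X)$ is
finite-dimensional. In particular, every homologically trivial
self-correspondence of $X$ is nilpotent on $\CH_0(X)$.
\end{thm}

For regular surfaces we obtain a necessary and sufficient condition, see
Corollary \ref{cor:surfaces}. Both statements come from a theorem on arbitrary
cohomology theories. A \emph{realization} is a $\Q$-linear symmetric monoidal
functor $H$ from Chow motives to finite-dimensional super vector spaces over a
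field of characteristic zero. A \emph{Weil cohomology} is such a functor with
values in $\Z$-graded spaces, for which $H^*(X)$ lies in degrees $[0,2d]$, the
Lefschetz motive has degree $2$, and $H^0(X)$ is a line for connected $X$. No
Lefschetz theorem is included in these definitions. The hard Lefschetz theorem
would say that each Jordan block of $L$ of size $m+1$ begins in degree $d-m$.

\begin{thm}\label{intro:parity}
Assume \textup{(B)} and let $H$ be any realization. Then each Jordan block of
size $m+1$ of $L$ on $H(X)$ has parity $d-m$.
\end{thm}

Parity cannot be replaced by degree, see Remark \ref{rmk:quintic}. The geometric
part of the proof needs no conjecture and gives the next theorem. Weight
complexes \cite{GS}, \cite{Bon} extend a Weil cohomology to all varieties, see
\ref{para:excess}.

\begin{thm}\label{intro:HL}
Let $H$ be a Weil cohomology whose extension satisfies $H^n(V)=0$ for all affine
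varieties $V$ and all $n>\dim V$. Then $H$ satisfies the hard Lefschetz theorem.
\end{thm}

Over a finite field, Katz--Messing \cite{KM} derive the hard Lefschetz theorem
from the weak one by comparing Frobenius eigenvalues with those on $\ell$-adic
cohomology. No such comparison is available here.

We do not prove that (B) alone implies finite-dimensionality, which was the aim
of this work. Remark \ref{rmk:gap} describes the case which remains.

The proofs have two parts. In \S\ref{sec:deg} we degenerate double covers of
$X$ to a variety containing two copies of $X$. A class violating the hard
Lefschetz theorem gives a class near the special fibre whose weight is too large
by one. The weight of its square is too large by two, and this forces the square
to extend over the whole base curve. The squaring is modelled on Deligne's
argument in \cite[1.8.4]{WeilII}. In \S\ref{sec:curves} we show that (B) excludes
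such global classes. This is the analogue in higher rank of the Riemann--Roch
argument above. Line bundles with modulus are replaced by vector bundles
trivialized along $D$, and class field theory by Lafforgue's theorem \cite{Laf}.
We use the averaging functors of Frenkel--Gaitsgory--Vilonen \cite{FGV}, and the
vanishing itself is a geometric form of the method of Godement--Jacquet
\cite{GJ}. The two parts are combined in \S\ref{sec:main}.

\section{Realizations and weights}

\begin{para}\label{para:DM}
Varieties are quasi-projective over $\C$ and need not be connected. We write
$\DM(S)$ for the category of constructible rational motives over $S$, with its
six operations and its Betti realization, see \cite{Ayoub}, \cite{AyoubB},
\cite{CD}. A motive vanishes if its fibres at all geometric points vanish. For
$p:V\to\operatorname{Spec}\C$ we put $R\Gamma(V,-)=p_*$ and
$R\Gamma_c(V,-)=p_!$, and we write $h(V)=p_*\one$ and $h_c(V)=p_!\one$.

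A \emph{Chow motive} over $S$ is a summand of a sum of objects
$f_*\one(m)[2m]$, where $f$ is projective with smooth source. These form the
heart of a weight structure, which is compatible with the six operations
\cite{BonRel}.
\end{para}

\begin{para}\label{para:facts}
We say that a motive $M$ has \emph{sign} $n\in\Z/2$ if, for some $r$, we have
$\bigwedge^rM=0$ when $n$ is even and $\Sym^rM=0$ when $n$ is odd. It is
\emph{Schur-finite} if some Schur functor kills it. We use the following facts
over an algebraically closed field.
\begin{enumerate}[label=(\arabic*)]
\item\label{f1} The Schur-finite motives form a thick triangulated subcategory,
stable under tensor products and duals \cite{Mazza}.
\item\label{f2} A numerically trivial endomorphism of a finite-dimensional Chow
motive is nilpotent \cite{Kimura}.
\item\label{f3} Algebraically trivial cycles are smash-nilpotent, and
smash-nilpotent endomorphisms are nilpotent \cite{Voe}.
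\item\label{f4} Under (B), the category of complex motives modulo homological
equivalence is abelian and semisimple \cite{Kleiman}, \cite{Jannsen}.
\end{enumerate}
\end{para}

\begin{para}\label{para:excess}
The weight complex $t(M)$ of $M\in\DM(\C)$ is a bounded complex of Chow motives
up to homotopy. The functor $t$ is exact and symmetric monoidal \cite{Bon},
\cite{Aoki}. For a Weil cohomology or a realization $H$ we put
\[H^{n,e}(M)=H^{-e}\big(H^{n+e}(t(M))\big),\qquad
H^n(M)=\bigoplus_{e\in\Z}H^{n,e}(M),\]
and $H^n(V)=H^n(h(V))$. Here $n\in\Z$ or $n\in\Z/2$, respectively. We call $e$
the \emph{excess}. For Betti cohomology $H^{n,e}(V)$ is the graded piece of
weight $n+e$ of the singular cohomology in degree $n$.

The functor $M\mapsto H^*(M)$ satisfies the K\"unneth formula, hence commutes
with duals. Tate twists do not change $H^n$. A triangle $M'\to M\to M''$ gives
exact sequences
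\begin{equation}\label{eq:les}
H^{n,e}(M')\to H^{n,e}(M)\to H^{n,e}(M'')\to H^{n+1,e-1}(M').
\end{equation}
All classes of a Chow motive have excess $0$, and all classes of $h_c(V)$ have
excess $\le0$. If $E$ is a projective simple normal crossing variety, then
$H^{n,0}(h(E))$ is the space of tuples of classes on the components which agree
on the double intersections. If $M$ has sign $n$, then $H^m(M)=0$ for
$m\not\equiv n$ mod $2$.

The same definitions apply to a realization of a rigid tensor subcategory
$\sC$ of Chow motives, and to the thick subcategory of $\DM(\C)$ which $\sC$
generates.
\end{para}

\begin{lem}\label{lem:enough}
Let $\sC$ be a full rigid pseudo-abelian tensor subcategory of Chow motives
whose objects are Schur-finite. If $M\in\sC$ and $H(M)$ has pure parity $n$ for
every realization $H$ of $\sC$, then $M$ has sign $n$.
\end{lem}
\begin{proof}
Let $b$ be the absolute value of the Euler characteristic of $M$. Put
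$N=\bigwedge^{b+1}M$ if $n$ is even and $N=\Sym^{b+1}M$ if $n$ is odd. All
realizations kill $N$. Suppose $N\ne0$, and choose a tensor ideal $I$ of
morphisms which is maximal among those not containing $\mathrm{id}_N$. If
$f,g\notin I$ and $f\otimes g\in I$, then $\mathrm{id}_{N\otimes N}\in I$. This
is impossible, since $N$ is a summand of $N\otimes N^\vee\otimes N$. So tensor
products of nonzero morphisms are nonzero in $\sC/I$.

An essentially small rigid $\Q$-linear tensor category with this property and
with Schur-finite objects has a faithful tensor functor to super vector spaces
over a field. This is O'Sullivan's extension \cite{OS} of Deligne's theorem
\cite{DelTens}, see also \cite{Kahn}. We obtain a realization which does not
kill $N$, a contradiction.
\end{proof}

\begin{para}\label{para:Psi}
Let $S\subset\A^1$ be a neighbourhood of $0$, and let $i:\{0\}\to S$ and
$j:S^*=S\setminus\{0\}\to S$ be the inclusions. Put $\partial=i^*j_*$. Ayoub's
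nearby cycle functor $\Psi:\DM(S^*)\to\DM(\C)$ is exact and symmetric monoidal,
and there is a natural map $\partial\to\Psi$ compatible with products, see
\cite[Chapter 3]{Ayoub}. For a projective morphism $f:\sX\to S$ with special
fibre $E$ we have $\Psi(j^*f_*\one)=R\Gamma(E,\Psi_f\one)$. We need two further
facts.
\begin{enumerate}[label=(\arabic*)]
\item\label{P1} Let $f$ be strictly semistable, let $E_1$ be a component of $E$,
and let $u$ be the inclusion into $E_1$ of the complement of the other
components. Then $\Psi_f\one|_{E_1}=u_*\one$, see \cite[\S3.3]{Ayoub}.
\item\label{P2} Let $\sX$ be smooth of dimension $d$, and suppose the critical
points of $f$ are nondegenerate. Then the cone of $h(E)\to\Psi(j^*f_*\one)$ is a
sum of Tate twists of $\one[1-d]$.
\end{enumerate}
The second follows from the first. After extracting a square root of the
parameter and blowing up the critical points, the stalks of $\Psi_f\one$ at
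these points become motives of smooth affine quadrics of dimension $d-1$.
\end{para}

\section{A degeneration of double covers}\label{sec:deg}

No conjecture is assumed in this section.

\begin{para}\label{para:family}
Let $X\subset\P^N$ be smooth, projective and of pure dimension $d\ge1$. Let
$Y=\{s=0\}$ be a smooth hyperplane section. Choose a quadratic form $q$ such
that $Z=Y\cap\{q=0\}$ is a smooth divisor on $Y$. Let $v$ range over the affine
cone over $X$, and define
\[\bar V=\big\{([v:z:w],\tau)\in\P^{N+2}\times\A^1\ :\
s(v)=\tau z,\quad q(v)=w^2-z^2\big\}.\]
The involution $w\mapsto-w$ acts on $\bar V$, and a superscript $-$ will denote
anti-invariant parts. The fibre over $\tau\ne0$ is the double cover
$w^2=q+s^2/\tau^2$ of $X$. The fibre over $0$ contains the two points
$p_\pm=[0:1:\pm1]$, and $\bar V\to\A^1$ is smooth at all its other points. Near
$p_\pm$ the variety $\bar V$ is \'etale over the cone, and $\tau=s(v)$ in the
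chart $z=1$.

Let $\sX\to\bar V$ be the resolution obtained by replacing the cone with the
total space of $\sO_X(-1)$. By properness there is a neighbourhood $S$ of $0$
over which $f:\sX\to S$ is strictly semistable and is smooth away from $0$. We
restrict $\sX$ and $\bar V$ to $S$. The special fibre is
\[E=X_+\cup E_0\cup X_-.\]
Here $X_\pm\cong X$ are disjoint and have normal bundle $\sO(-1)$. The component
$E_0\to Y$ is the conic bundle $(w+z)(w-z)=q(v)$, with $v\in\sO_Y(-1)$. It meets
$X_\pm$ in a section $Y_\pm\cong Y$. Over $Y\setminus Z$ it is a $\P^1$-bundle,
and over $Z$ it is the union of two $\P^1$-bundles $Z_\pm$. The divisor of
$(w+z)/(w-z)$ gives
\begin{equation}\label{eq:div}
2[Y_+]+[Z_+]=2[Y_-]+[Z_-]\quad\text{in }\CH^1(E_0).
\end{equation}
Put $\sF=(j^*f_*\one)^-\in\DM(S^*)$. By \ref{para:Psi}\ref{P1} there is a
triangle
\begin{equation}\label{eq:PsiF}
h_c\big(E_0\setminus(Y_+\cup Y_-)\big)^-\to\Psi\sF\to h(X\setminus Y).
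\end{equation}
\end{para}

\begin{prop}\label{prop:square}
Let $H$ be a Weil cohomology or a realization, and let $L$ be the Lefschetz
operator of $Y$. Let $\eta\in H^{n-1}(X)$ satisfy
\[L\eta=0,\qquad\eta|_Z=0,\qquad\eta|_Y\ne0.\]
Let $\chi$ be the anti-invariant part of the direct image of $\one$ under an
\'etale double cover of $S$, possibly split, and put
$\sG=\sF\otimes\sF\otimes j^*\chi$. Then the map
\[H^{2n}\big(R\Gamma_c(S,j_*\sG)\big)\to H^{2n}\big(R\Gamma(S^*,\sG)\big)\]
is not zero.
\end{prop}
\begin{proof}
\begin{claim}\label{claim:theta}
There is a class $\theta\in H^{n,1}(\partial\sF)$ with nonzero image in
$H^n(\Psi\sF)$.
\end{claim}
Let $g$ be the inclusion of $\sX\setminus(X_+\cup X_-)$ into $\sX$, and put
$A=R\Gamma(E,(g_*\one)|_E)$. Purity gives a triangle
\[h(X_+\sqcup X_-)(-1)[-2]\to h(E)\to A.\]
Consider the image of $(\eta,-\eta)$ in $H^{n+1,0}(h(E))$. On $X_\pm$ it is
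$\mp L\eta=0$. On $E_0$ it is the product of $[Y_+]-[Y_-]$ with the pullback of
$\eta|_Y$. This vanishes by \eqref{eq:div} and the projection formula, because
$\eta|_Z=0$. By \eqref{eq:les} there is thus an anti-invariant class in
$H^{n,1}(A)$ with boundary $(\eta,-\eta)$. Let $\theta$ be its image under
$A^-\to\partial\sF$.

Let $u:X\setminus Y\to X=X_+$ be the inclusion. By \ref{para:Psi}\ref{P1} we have
a map $(g_*\one)|_{X_+}\to u_*\one$ compatible with the units. On the cones of
the units it induces a map
\[\one_X(-1)[-1]\to\one_Y(-1)[-1].\]
Such a map is a locally constant function $Y\to\Q$, so it can be read off from
the Betti realization. Locally $\tau=xy$, where $x$ is an equation of $X_+$, and
$d\log x=-d\log y$ on the Milnor fibre. Hence the function is $-1$. The image of
$\theta$ in $H^n(X\setminus Y)$ under \eqref{eq:PsiF} therefore has residue
$-\eta|_Y\neq0$. This proves the claim.

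We have $\partial\sG\cong\partial(\sF\otimes\sF)$, as $\chi$ is invertible on
$S$. The product $\theta\otimes\theta$ defines a class in
$H^{2n,2}(\partial\sG)$. It is nonzero, since its image in
$H^{2n}(\Psi\sF\otimes\Psi\sF)$ is nonzero by the K\"unneth formula. Now use
the triangle
\[R\Gamma_c(S^*,\sG)\to R\Gamma_c(S,j_*\sG)\to\partial\sG.\]
Its first term is a summand of $h_c$ of a variety, so $H^{2n+1,1}$ vanishes on
it. Hence $\theta\otimes\theta$ lifts to the middle term. The second map of the
triangle factors through $R\Gamma(S^*,\sG)$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:HL}]
We may assume that $L$ is very ample, and we keep the notation of
\ref{para:family}. The hypothesis for $X\setminus Y$ and duality give the weak
Lefschetz theorem: $H^m(X)\to H^m(Y)$ is injective for $m\le d-1$ and bijective
for $m\le d-2$. For $m\le d-2$ the map $L^{d-m}$ is the composite of restriction
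to $Y$, the corresponding Lefschetz map of $Y$, and the Gysin map. By induction
on $d$ it thus suffices to prove that $L:H^{d-1}(X)\to H^{d+1}(X)$ is injective;
the two spaces are dual to each other.

Let $\eta\neq0$ be in the kernel. Then $\eta|_Y\ne0$. The Gysin map
$H^{d-1}(Z)\to H^{d+1}(Y)$ is injective by the weak Lefschetz theorem for
$Z\subset Y$, and it sends $\eta|_Z$ to $2(L\eta)|_Y=0$. So $\eta|_Z=0$.
Proposition \ref{prop:square}, with $\sG=\sF\otimes\sF$, gives
$H^{2d}(R\Gamma_c(S,j_*\sG))\neq0$. The Verdier dual of $\sG$ is
$\sG(2d+1)[4d+2]$. Hence
\begin{equation}\label{eq:nonzero}
H^{2d+2}\big(R\Gamma(S,j_!\sG)\big)\ne0.
\end{equation}
By proper base change, $R\Gamma(S,j_!\sG)$ is the part of the fibre of
\[h(\bar V\times_S\bar V)\to h(\bar V_0\times\bar V_0)\]
which is anti-invariant under both involutions.

Let $V\subset\bar V$ be the affine open subset $w\neq0$. Its complement $W$ is
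smooth over $S$, and so is $\bar V$ along $W$. For any variety $T$ over $S$,
purity identifies the cone of $h(\bar V\times_ST)\to h(V\times_ST)$ with
$h(W\times_ST)(-1)[-1]$, on which the involution acts trivially. Applying this
to both factors, we may replace $\bar V$ by $V$ above. But $V\times_SV$ and
$V_0\times V_0$ are affine, of dimensions $2d+1$ and $2d$. So the hypothesis
contradicts \eqref{eq:nonzero}.
\end{proof}

\begin{rmk}\label{rmk:quintic}
There is a Weil cohomology for which both Lefschetz theorems fail. Let $G$ be
the Tannaka group of polarizable rational Hodge structures, and let $T$ be a very
general quintic threefold. The derived group of the Mumford--Tate group of
$H^3(T)$ is $\Sp_{204}$. As $G$ is connected and pro-reductive, there is a lift
$\Sp_{204}\to G_\C$ with normal image. Let $\mu$ be the cocharacter of this
factor with weights $(2,0,\ldots,0,-2)$.

Suppose the representation of highest weight $(\lambda_1\ge\lambda_2\ge\cdots)$
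occurs in $H^m(X,\C)$. Since $h^{3,0}(T)=1$, some Hodge type $(a,b)$ of $H^m(X)$
has $|a-b|\ge3\lambda_1$. So the weights of $\mu$ on $H^m(X,\C)$ are even and at
most $\frac23\min(m,2d-m)$ in absolute value. Adding them to the degree turns
complex Betti cohomology into a new Weil cohomology. For it $H^1(T)$ is a line
which is killed by $L$ and by restriction to a hyperplane section.
\end{rmk}

\section{A vanishing theorem for ramified motives on curves}\label{sec:curves}

From now on we assume (B). Let $\chi\in\DM(\Gm)$ be the anti-invariant part of
the direct image of $\one$ under squaring. Then $R\Gamma_c(\Gm,\chi)=0$.

\begin{thm}\label{thm:curve}
Let $U\subsetneq\A^1$ be an open subset containing $0$, and put
$U^*=U\setminus\{0\}$. Let $P$ be a summand of $\pi_*\one$ for a smooth projective
morphism $\pi$ to $U$. Assume that the Betti realization of $P$ is concentrated
in degree $m$, and that all geometric fibres of $P$ have sign $m$. Then
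$R\Gamma_c(U^*,P\otimes\chi)$ and $R\Gamma(U^*,P\otimes\chi)$ have sign $m+1$.
\end{thm}

The next lemma is the only place where (B) is used.

\begin{lem}\label{lem:lift}
Let $\sK_1$ and $\sK_2$ be Chow motives over a variety $T$. Suppose that, after
an extension of coefficients, the Betti realization of $\sK_1$ is a summand of a
finite sum of shifts of that of $\sK_2$. Then there are a Chow motive $N$ over
$\C$ and morphisms $\sK_1\to N\otimes\sK_2\to\sK_1$ whose composite has the
identity as Betti realization.
\end{lem}
\begin{proof}
Put $A_{ab}=R\Gamma(T,\uHom(\sK_a,\sK_b))$. These motives have weights $\ge0$.
Choose weight complexes $\cdots\to A_{ab}^{-1}\to A_{ab}^0$ for them, together
with the maps $A_{ab}^0\to A_{ab}$. In this proof $H$ is Betti cohomology. The
lowest weight part of $H^n(A_{ab})$ is
\[W_nH^n(A_{ab})=\operatorname{Coker}\big(H^n(A_{ab}^{-1})\to H^n(A_{ab}^0)\big).\]
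By assumption the identity, a class of weight $0$ in $H^0(A_{11})$, lies in the
image of the composition map $A_{21}\otimes A_{12}\to A_{11}$. Morphisms of
motives are strict for the weight filtration, so it lies in the image of
$H^0(A^0_{21}\otimes A^0_{12})$.

The maps from the Chow motives $\one$ and $A^0_{21}\otimes A^0_{12}$ to $A_{11}$
lift to $A_{11}^0$. Thus the class of $\one\to A_{11}^0$ lies in the image, on
cohomology, of the morphism of Chow motives
\[(A^0_{21}\otimes A^0_{12})\oplus A_{11}^{-1}\to A_{11}^0.\]
By \ref{para:facts}\ref{f4} it has an algebraic preimage. Let
$\xi:\one\to A^0_{21}\otimes A^0_{12}$ be its first component. We take
$N=A_{21}^0$ and the evaluation maps
\[\sK_1\xrightarrow{\ \xi\ }A^0_{21}\otimes A^0_{12}\otimes\sK_1
\to A^0_{21}\otimes\sK_2\to\sK_1.\qedhere\]
\end{proof}

\begin{para}\label{para:sym}
We identify the symmetric power $U^{(r)}$ with a space of monic polynomials of
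degree $r$. For a motive or a complex of sheaves $M$ on $U$, let $M^{(r)}$ be
the $\mathfrak S_r$-invariant part of the direct image of $M^{\boxtimes r}$ on
$U^{(r)}$. The motive $\chi^{(r)}$ on $U^{*(r)}$ is the pullback of $\chi$ by the
constant coefficient. We call $\sK\in\DM(U^{(r)})$ \emph{acyclic} if
\[R\Gamma_c(U^{*(r)},\sK\otimes\chi^{(r)})=0.\]
We write $*$ for convolution along the addition maps
$U^{(r)}\times U^{(r')}\to U^{(r+r')}$. The convolution of an acyclic motive with
any motive is acyclic, by the K\"unneth formula.
\end{para}

\begin{para}\label{para:Hecke}
Let $E$ be an irreducible summand, of rank $n$, of the semisimple
$\Ql$-local system defined by $P[m]$. Let $D=\P^1\setminus U$ with its reduced
structure, and let $\delta\ge2$ be its degree. Denote by $\sB$ the stack of
vector bundles of rank $n$ on $\P^1$ trivialized along $D$. Denote by $\Mod_r$
the stack of inclusions $\sE'\subset\sE$ of such bundles whose quotient has
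length $r$ and is supported in $U$. We have morphisms
\[\sB\xleftarrow{\ a\ }\Mod_r\xrightarrow{\ b\ }\sB\times U^{(r)},\]
where $a$ remembers $\sE'$, and $b$ remembers $\sE$ and the divisor of
$\sE/\sE'$. The first is smooth and the second is projective. Put $T_r=b_*a^*$.
We use the same notation in the presence of an additional parameter space.

We fix the integers
\[c=n\delta,\qquad r_0=n^2\delta,\qquad r=n(c+\delta).\]
Call $\bigoplus\sO(a_\nu)$ \emph{balanced} if all $|a_\nu-a_{\nu'}|\le c$. Let
$R$ and $R'$ be smooth varieties which are torsors under general linear groups
over the open substacks of balanced bundles with degrees in $[0,n)$ and in
$[r_0+r,r_0+r+n)$, respectively. Let $\sB'\subset\sB$ be an open substack of
finite type containing all subbundles of colength $r$ of the bundles
parametrized by $R'$.

If $\sY$ is a smooth stack and $g:\sY\to R\times\sB'$ is projective, then
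\[\sZ=\sY\times_{\sB}\Mod_r\times_{\sB}R'\]
is a smooth variety, projective over $R\times R'\times U^{(r)}$. The direct image
of $\one_{\sZ}$ is a Chow motive $\sK_g$ over $R\times R'\times U^{(r)}$, with
$\ell$-adic realization $T_rg_*\Ql$.
\end{para}

\begin{lem}\label{lem:acyclic}
The restriction of $\sK_g$ to $\{x\}\times U^{(r)}$ is acyclic for every closed
point $x\in R\times R'$.
\end{lem}
\begin{proof}
Let $x=(e,e')$ and let $\sE$ be the bundle defined by $e'$. Let $\sZ_x^*$ be the
part of $\sZ$ over $\{x\}\times U^{*(r)}$. Take a geometric point of $\sY_e$, with
bundle $\sE'$. The fibre of $\sZ_x^*\to\sY_e$ over it is
\[\Phi=\{\varphi:\sE'\to\sE\ :\ \varphi|_D=\mathrm{id},\ \det\varphi(0)\neq0\}.\]
Since $\infty\in D$, the constant coefficient of the divisor of $\varphi$ is a
fixed multiple of $\det\varphi(0)$.

Write $\sE'=\sE''\oplus\sL$, with $\sL$ a line bundle of degree at most
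$(\deg\sE-r)/n$. As $\sE$ is balanced and $r/n=c+\delta$, the bundle
$\sL^{-1}\otimes\sE(-D)$ is globally generated. Fix $\varphi|_{\sE''}$. The
choices of $\varphi|_{\sL}$ with the prescribed restriction to $D$ form an affine
space, on which $\det\varphi(0)$ is an affine-linear function. By global
generation this function is zero or nonconstant. So the nonempty fibres of
$\varphi\mapsto\varphi|_{\sE''}$ on $\Phi$ are products of an affine space with
$\Gm$, on which $\chi^{(r)}$ is the pullback of $\chi$. Hence
$R\Gamma_c(\Phi,\chi^{(r)})=0$.

It follows that $R\Gamma_c(\sZ_x^*\times_{\sY_e}T,\chi^{(r)})=0$ for every
variety $T$ over $\sY_e$. We apply this to the terms of the \v Cech nerve of a
smooth atlas of $\sY_e$. By descent, $R\Gamma_c(\sZ_x^*,\chi^{(r)})$ is a colimit
of twists and shifts of these motives, so it vanishes.
\end{proof}

\begin{lem}\label{lem:aut}
One can choose $g$ such that $T_rg_*\Ql$ has a direct summand
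$\sA\boxtimes E^{(r)}$, where $\sA$ is a shift of a simple perverse sheaf on
$R\times R'$.
\end{lem}
\begin{proof}
Let $\Av$ be the averaging functor of degree $r_0$ attached to $E^\vee$, see
\cite{FGV}. It consists of pulling back to $\Mod_{r_0}$ by $a$, tensoring with
Laumon's sheaf of $E^\vee$, and taking the direct image with compact supports to
$\sB$. Let $\gamma:R\to R\times\sB$ be the graph of the given map, and put
$\sG=\Av(\gamma_!\Ql)$.

\begin{claim}\label{claim:const}
Some perverse cohomology sheaf of $T_r\sG$ on $R\times R'\times U^{(r)}$ has a
simple constituent of the form $\sA\boxtimes E^{(r)}[r]$.
\end{claim}
Assume the claim. Laumon's sheaf is a summand of the direct image of
$(E^\vee)^{\boxtimes r_0}$ from the stack of complete flags between $\sE'$ and
$\sE$, and $E^\vee$ occurs in the cohomology of $\pi$. Hence a shift of $\sG$ is
a summand of $g^\circ_!\Ql$ for a smooth variety
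$g^\circ:\sY^\circ\to R\times\sB$. The stack $\sB'$ is a quotient of a smooth
variety by a general linear group. By equivariant compactification and
resolution, $g^\circ$ has a projective compactification over $R\times\sB'$ with
smooth source and simple normal crossing boundary. Let $\sY$ be the disjoint
union of its closed strata, including the whole space. Then $g^\circ_!\Ql$ is an
iterated extension of shifts of summands of $g_*\Ql$. So the constituent of the
claim occurs in $T_rg_*\Ql$, where it is a summand by the decomposition theorem.

We prove the claim. It concerns finitely many complexes on varieties. By
\cite[\S6.1]{BBD} we may check it after spreading out and specializing to a
general closed point, provided $\sA$ is found among the constituents of a complex
fixed beforehand. This complex will be $\zeta^*\sG$, where
$\zeta(\sE)=\sE(-\frac rn[0])$. So we work over a finite field $\F_q$, and $E$ is
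a tame and geometrically irreducible lisse Weil sheaf. We may assume that its
determinant has finite order, and we identify $\Ql$ with $\C$.

Let $\F$ be a finite extension of $\F_q$. The spherical Hecke operators at the
places of $U_\F$ are commuting bounded normal operators on $L^2(\sB(\F))$. By the
spectral decomposition \cite{MW}, this space is a direct integral whose systems of
eigenvalues come from representations induced from twists of cuspidal
representations. These have depth zero along $D$. By \cite{Laf} the systems of
eigenvalues are thus those of semisimple tame lisse Weil sheaves $\sigma$ of
rank $n$ on $U_\F$. Conversely, by \cite{Laf} again, there is a nonzero cusp form
on $\sB(\F)$ with $\sigma=E$.

For $\Delta\in U^{(r)}(\F)$, let $T_\Delta$ be the operator of summation over the
subbundles with divisor $\Delta$, and let $t_\sigma(\Delta)$ be the Frobenius
trace of $\sigma^{(r)}$ at $\Delta$. Put $\rho=|\F|^{(n-1)/2}$. With the
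appropriate normalization of $\sigma$, the operators $T_\Delta$, $\zeta^*$ and
$\Av$ have the eigenvalues
\begin{equation}\label{eq:eigen}
\rho^{r}\,t_\sigma(\Delta),\qquad
\det(\mathrm{Fr}_0\,|\,\sigma)^{r/n},\qquad
\rho^{r_0}\,[u^{r_0}]\,L(U_\F,\sigma\otimes E^\vee,u),
\end{equation}
where $[u^{r_0}]$ denotes the coefficient of $u^{r_0}$. These are the usual
formulas for the Satake transform; for Laumon's sheaf see \cite{Laumon},
\cite{FGKV}.

Suppose $\sigma$ is not geometrically isomorphic to $E$. Then
$\sigma\otimes E^\vee$ has no geometric coinvariants, so its $L$-function is a
polynomial of degree $n^2(\delta-2)<r_0$, and the third eigenvalue vanishes.
Otherwise $\sigma$ is a constant twist of $E$, and twisting multiplies the first
two eigenvalues by the same factor. We conclude that
\begin{equation}\label{eq:oper}
T_\Delta\circ\Av=\rho^{r}\det(\mathrm{Fr}_0\,|\,E)^{-r/n}\,t_E(\Delta)\cdot
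\zeta^*\circ\Av .
\end{equation}
This holds for all $\F$ and $\Delta$. By the Chebotarev theorem, $T_r\sG$ has the
same class as a constant twist of $\zeta^*\sG\boxtimes E^{(r)}$ in the
Grothendieck group of Weil sheaves on $R\times R'\times U^{(r)}$. The perverse
sheaf $E^{(r)}[r]$ is geometrically simple. It therefore remains to show that the
trace function of $\zeta^*\sG$ is nonzero on $(R\times R')(\F_q)$.

We have $L(U,E\otimes E^\vee,u)=p(u)/(1-qu)$, where $\deg p\le r_0$. Since $E$ is
pure \cite{Laf}, we have $p(1/q)\neq0$ by \cite{WeilII}. So $\Av$ has a nonzero
eigenvalue on the cusp form attached to $E$. Cusp forms are supported on balanced
bundles: if two consecutive degrees in the splitting of a bundle differ by at
least $\delta$, then the value at that bundle equals a constant term. Hence the
integral kernel of $\Av$ is nonzero at some pair of balanced bundles. After
twisting both by a line bundle, the first has degree in $[0,n)$. Rational points
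lift to torsors under general linear groups, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
The dual of $P$ satisfies the same hypotheses, up to a twist and an even shift.
So it suffices to treat $R\Gamma_c$. Let $E_1,\dots,E_k$ be the irreducible
summands of the local system defined by $P[m]$.

For each $E_\nu$ we apply Lemma \ref{lem:aut}, and write $r_\nu$ for the integer
$r$ of \ref{para:Hecke}. Cut $R\times R'$ by general hyperplanes until the
support of $\sA$ is finite, and keep a neighbourhood $T_\nu$ of a point $x_\nu$
of this support which excludes the others. By Bertini's theorem $\sZ$ remains
smooth. We obtain a Chow motive $\sK_\nu$ over $T_\nu\times U^{(r_\nu)}$. Its
restriction to $x_\nu$ is acyclic by Lemma \ref{lem:acyclic}, and a shift of the
sheaf $E_\nu^{(r_\nu)}$, placed on $\{x_\nu\}\times U^{(r_\nu)}$, is a summand of
its realization.

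Now put $r=\sum r_\nu$, $T=\prod T_\nu$ and $x=(x_\nu)$. Embed each $T_\nu$ in
$T$ through $x$, and define a Chow motive over $T\times U^{(r)}$ by
\[\sK=\bigoplus_\nu\sK_\nu*P^{*(r-r_\nu)}.\]
Its restriction $\sK_x$ to $x$ is acyclic. The motive $M=(P[m])^{(r)}$ is a shift
of a Chow motive. Its realization is the sum of the sheaves
$E_1^{(a_1)}*\cdots*E_k^{(a_k)}$ with $\sum a_\nu=r$. In each of them some
$a_\nu$ is at least $r_\nu$. So each, placed on $\{x\}\times U^{(r)}$, is a
summand of a shift of the realization of $\sK$. We apply Lemma \ref{lem:lift} and
restrict to $x$. This gives morphisms
\[M\to N\otimes\sK_x[rm]\to M\]
whose composite $\alpha$ realizes to the identity.

The fibre of $M$ at a geometric point $\sum m_\nu[y_\nu]$ is
$\bigotimes\Sym^{m_\nu}(P_{y_\nu}[m])$, a shift of a finite-dimensional Chow
motive. On this fibre $\alpha-\mathrm{id}$ is numerically trivial, as one sees by
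specializing to closed points. By \ref{para:facts}\ref{f2}, $\alpha$ is invertible
on every geometric fibre, and hence invertible. Thus $M$ is a summand of an
acyclic motive, and
\[\Sym^r\big(R\Gamma_c(U^*,P\otimes\chi)[m]\big)
=R\Gamma_c(U^{*(r)},M\otimes\chi^{(r)})=0.\qedhere\]
\end{proof}

\section{The Lefschetz operator and finite-dimensionality}\label{sec:main}

We continue to assume (B). Let $X\subset\P^N$ be smooth, projective and of pure
dimension $d$, and let $q$ be a quadratic form which cuts out a smooth divisor on
$X$. We write $M(X,q)$ for the anti-invariant part of the motive of the double
cover $w^2=q$. Its Betti realization lies in degree $d$, by the affine Lefschetz
theorem and duality. The geometric fibres of the motive $\sF$ of
\ref{para:family} are of this form. We apply statements on complex varieties to
geometric generic fibres by identifying their base field with $\C$.

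\begin{prop}\label{prop:double}
The motive $M(X,q)$ has sign $d$, and $h(X)$ is Schur-finite.
\end{prop}
\begin{proof}
We use induction on $d$, the case $d=0$ being clear. By resolution of
singularities and \ref{para:facts}\ref{f1}, the motives of all varieties of
dimension $<d$ are Schur-finite.

Let $q'$ be a general quadratic form. Then $q$ and $q'$ span a Lefschetz pencil
$X_t=\{q=tq'\}$. Over the affine line $A=\P^1\setminus\{0\}$, with coordinate
$t^{-1}$, consider the projective family of the double covers $w^2=q$ of the
$X_t$. It is given by the equations $w^2=q$ and $q'=t^{-1}w^2$. Its total space is
smooth and its critical points are nondegenerate. Let $K\in\DM(A)$ be the
anti-invariant part of the direct image of $\one$. The locus $w=0$ does not
contribute to anti-invariant parts, so
\[M(X,q)=R\Gamma_c(A,K).\]

Choose an open set $0\in U\subsetneq\A^1$ over which $X_t$ is smooth. The double
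covers $w'^2=q'$ of the $X_t$ form a smooth projective family over $U$. Let $P$
be the anti-invariant part of its motive. Since $q=tq'$ on $X_t$, we have
$K|_{U^*}=P\otimes\chi$. By induction and Theorem \ref{thm:curve},
\begin{equation}\label{eq:sign}
R\Gamma_c(U^*,K)\ \text{ and }\ R\Gamma(U^*,K)\ \text{ have sign }d.
\end{equation}
Put $\Sigma=A\setminus U^*$. Let $\partial_y$ and $\Psi_y$ be the functors of
\ref{para:Psi} at a point $y\notin U^*$. We have triangles
\begin{gather}
R\Gamma_c(U^*,K)\to M(X,q)\to\bigoplus_{y\in\Sigma}K_y,\label{eq:t1}\\
R\Gamma_c(U^*,K)\to R\Gamma(U^*,K)\to
\bigoplus_{y\in\Sigma\cup\{0\}}\partial_yK,\label{eq:t2}
\end{gather}
and the first maps to the second.

By \eqref{eq:t1}, $M(X,q)$ is Schur-finite, for all pairs $(X,q)$ of dimension
$d$. So a Schur functor kills the motive $\sF$ of \ref{para:family}, after
shrinking $S$, and hence kills $\Psi\sF$. The first term of \eqref{eq:PsiF} is
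built from Tate twists of motives of varieties of dimension $<d$. Therefore
$h(X\setminus Y)$ and $h(X)$ are Schur-finite.

Thus Lemma \ref{lem:enough} applies to the category $\sC$ generated by the
varieties of dimension $\le d$. Let $H$ be a realization of $\sC$. All the motives
over $\C$ considered above lie in the thick subcategory generated by $\sC$. By
\ref{para:Psi}\ref{P2} the map $H^{d-1}(K_y)\to H^{d-1}(\Psi_yK)$ is injective.
It factors through $H^{d-1}(\partial_yK)$. By \eqref{eq:sign}, the connecting map
of \eqref{eq:t2} is injective on $H^{d-1}$. So the same holds for \eqref{eq:t1},
and \eqref{eq:sign} gives $H^{d-1}(M(X,q))=0$. Degrees are taken modulo two here,
so Lemma \ref{lem:enough} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:parity}]
We may assume $d\ge1$ and that $L$ is the class of a smooth hyperplane section
$\iota:Y\to X$. We use the notation of \ref{para:family}. By Proposition
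\ref{prop:double} the motive $\sF$ has sign $d$, and so has $\Psi\sF$.

\begin{claim}\label{claim:ker}
On $H(X)$ we have $\Ker L=\Ker\iota^*$ and $\Im L=\Im\iota_*$.
\end{claim}
The two equalities are dual to each other, and $L=\iota_*\iota^*$. So we have to
show that a homogeneous class $\eta$ with $L\eta=0$ vanishes on $Y$. We use
induction on $d$. The claim for $Y$ in its second Veronese embedding gives
$\eta|_Z=0$; for $d=1$ the scheme $Z$ is empty.

Choose a point $y\in S^*$, and translate $\chi$ so that it is ramified at $y$ and
$\infty$. Theorem \ref{thm:curve} applies to $P=\sF\otimes\sF$ on $U=S^*$, with
origin $y$. It shows that
\[R\Gamma(S^*\setminus\{y\},\sF\otimes\sF\otimes\chi)\]
has odd sign. If $\eta|_Y\ne0$, then Proposition \ref{prop:square}, applied over
$S\setminus\{y\}$, produces a nonzero even class of this motive. This
contradiction proves the claim.

Now let $\eta\in\Ker L$ have parity $d-1$. Since $\eta|_Y=0$, the classes
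$\eta,0,-\eta$ on $X_+,E_0,X_-$ define a class of $h(E)^-$. Its image in
$H(\Psi\sF)$ vanishes by parity. By \eqref{eq:PsiF}, $\eta$ vanishes on
$X\setminus Y$. Hence $\eta\in\Im\iota_*=\Im L$. This means that the Jordan blocks
of size one have parity $d$.

Finally we apply this to $X\times\P^m$ with the Segre polarization. The motive of
$\P^m$ realizes to a single even block of size $m+1$. In characteristic zero the
tensor product of two blocks of size $m+1$ contains a block of size one. So the
blocks of size $m+1$ in $H(X)$ have parity $d+m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:sl2}]
By \ref{para:facts}\ref{f3} it suffices to work modulo smash-nilpotent cycles.
These are killed by every realization. Put $\Theta=[L,\Lambda]$. The quotient of
the enveloping algebra of $\mathfrak{sl}_2$ by the $(d+1)$-st power of the raising
operator is the product of the endomorphism algebras of the irreducible
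representations of dimension $\le d+1$. As $L^{d+1}=0$, it follows that
$\prod_{|a|\le d}(\Theta-a)$ is smash-nilpotent.

Choose a rational polynomial $p$ whose value at an integer $a$ with $|a|\le d$ is
$1$ if $a\equiv d$ mod $2$, and $0$ otherwise. Then $p(\Theta)$ is idempotent
modulo smash-nilpotence. By \ref{para:facts}\ref{f3} it lifts to an idempotent
$e\in\CH^d(X\times X)$.

For any realization $H$, the triple makes the even and the odd part of $H(X)$ into
$\mathfrak{sl}_2$-modules. Their irreducible summands are Jordan blocks of $L$. On
a block of size $m+1$ the eigenvalues of $\Theta$ are congruent to $m$ mod $2$. By
Theorem \ref{intro:parity}, $H(e)$ is therefore the projector onto the even part.
All Chow motives are Schur-finite by Proposition \ref{prop:double}. Lemma
\ref{lem:enough} now shows that the images of $e$ and $1-e$ have even and odd
sign, respectively. The last assertion follows from \ref{para:facts}\ref{f2}.
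\end{proof}

\begin{para}
Let $X$ be a smooth connected projective surface with $H^1(X,\sO_X)=0$. Then
$h(X)$ is the sum of Tate motives and of the transcendental motive $t_2(X)$, whose
group of zero-cycles is the degree-zero part of $\CH_0(X)$, see \cite{KMP}. Let
$\pi$ be the projector onto $t_2(X)$, and consider the one-cycle
\[z=\pi\circ L\circ\pi\in\CH_1(X\times X).\]
It is the diagonal of an ample curve, corrected by external products.
\end{para}

\begin{cor}\label{cor:surfaces}
Assume \textup{(B)}. For $X$ as above, the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $h(X)$ is finite-dimensional;
\item for some $r\ge1$ we have
$\sum_{\sigma\in\mathfrak S_r}\operatorname{sgn}(\sigma)\,
(\mathrm{id}\times\sigma)_*z^{\times r}=0$ in $\CH_r(X^r\times X^r)$.
\end{enumerate}
They hold if $z$ is algebraically trivial. They imply that a self-correspondence
of $X$ which kills $H^0(X,\Omega^2_X)$ is nilpotent on zero-cycles of degree zero.
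\end{cor}
\begin{proof}
Condition (2) says that the morphism $\bigwedge^rz$ vanishes. Under (1) its source
$\bigwedge^rt_2(X)$ vanishes for large $r$.

Assume (2), and let $H$ be a realization. The odd part of $H(X)$ lies in
$H(t_2(X))$, and $L$ acts on it as $z$. On an odd space $\bigwedge^r$ is the
ordinary symmetric power, so $L$ vanishes there. By Theorem \ref{intro:parity} odd
blocks have even size. Hence the odd part is zero, and Lemma \ref{lem:enough}
gives (1).

The remaining assertions follow from \ref{para:facts}\ref{f3} and \ref{f2}, since
an endomorphism of $t_2(X)$ which kills the two-forms is homologically trivial.
\end{proof}

\begin{cor}\label{cor:Weil}
Assume \textup{(B)}. Then every Weil cohomology satisfies the weak and the hard
Lefschetz theorem for all smooth projective surfaces.
\end{cor}
\begin{proof}
Only degree one needs an argument. By Theorem \ref{intro:parity} all blocks of $L$
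on $H^1(X)\oplus H^3(X)$ have size two. So $L:H^1(X)\to H^3(X)$ is bijective. It
factors through the restriction to a hyperplane section, which is therefore
injective.
\end{proof}

\begin{rmk}\label{rmk:gap}
By Remark \ref{rmk:quintic}, Corollary \ref{cor:Weil} fails for threefolds. For a
regular surface, the possibility which our method leaves open is a realization
with a nonzero odd part, on which $L$ has only blocks of size two. Such a
realization would make the surface look as if it had a nonzero polarized Albanese
variety. The hypotheses on $L$ in Theorem \ref{intro:sl2} and Corollary
\ref{cor:surfaces} serve only to exclude blocks of this kind.
\end{rmk}

\end{document}
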